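\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\bK}{\mathbb{K}}

\begin{document}
\title{Universality of the crossover for the characteristic polynomials of 1D random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the correlation functions of characteristic polynomials of any even order $2k$ for $N\times N$ real symmetric band matrices of band width $W$. The entries are independent and have $4k$ finite moments. The variance profile is any symmetric stochastic matrix comparable to a band. In the bulk of the spectrum we prove that the normalized correlation function equals a Feynman--Kac functional of the Brownian motion on $Sp(2k)/(Sp(k)\times Sp(k))$, up to an error $O(W^{-c})$ which is uniform in $N\ge W$. The time of the Brownian motion is the electrical resistance defined by the profile. This gives the whole crossover at $W\sim\sqrt N$, with no gaps between the regimes. The Hermitian analogue is proved as well.
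\end{abstract}

\section{Introduction}

A one-dimensional random band matrix (RBM) is an $N\times N$ random matrix whose entries are negligible at distances much larger than $W$ from the diagonal. Numerical experiments \cite{CMI} and the $\sigma$-model calculation of Fyodorov and Mirlin \cite{FM} predict delocalization and Wigner--Dyson statistics for $W\gg\sqrt N$, and localization and Poisson statistics for $W\ll\sqrt N$.

Much of this picture is now proved. The range $W\ge N^{1/2+\varepsilon}$ was treated by Yau and Yin \cite{YY} and, for general entries and profiles, by Erd\H{o}s and Riabov \cite{ER}. Localization on the scale $W^2$ is due to Drogin \cite{Dr}, and Poisson statistics for a Gaussian block model with $W^2\log N\ll N$ to Fan and Zou \cite{FZ}. At the threshold, the limiting point process was constructed for complex Gaussian block models by Ghosal and Remy \cite{GR} in the Hermitian case and by Han \cite{Han} in the non-Hermitian case. Han's limit is expressed through matrix Brownian bridges.

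The threshold was seen earlier in the correlation functions of characteristic polynomials
\[
F_{2k}(\lambda_1,\dots,\lambda_{2k})=\bE\prod_{l=1}^{2k}\det(\lambda_l-H).
\]
These are averages of unbounded quantities, so their asymptotics do not follow from the convergence of the point process. For Gaussian Hermitian RBM, the function $F_2$ was analyzed in the three regimes by T.~Shcherbina and M.~Shcherbina \cite{S14,SS17,S19} (see \cite{SS26} for non-Hermitian matrices). The real symmetric case above the threshold was treated in \cite{S15}.

The work closest to ours is that of T.~Shcherbina \cite{S20}. It deals with real symmetric Gaussian matrices made of $n\times n$ blocks of size $W$, with block variances
\begin{equation}\label{block}
J=(1+\beta\Delta^{(0)})/W,
\end{equation}
where $\Delta^{(0)}$ is the discrete Neumann Laplacian and $\beta<1/4$. The limit of the normalized $F_2$ is found there for $W\gg n\gg1$, for $n=C_*W$, and for $1\ll W\le n/\log^2n$.

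All these results on $F_{2k}$ require $k=1$, Gaussian entries and a special profile. More is known for mean-field models: see \cite{BH,BS} for GOE, \cite{Ko} for real Wigner matrices with $k=1$, and \cite{S11} for Hermitian Wigner matrices with symmetrically distributed entries. The aim of this paper is to remove the three restrictions for RBM, together with the conditions relating $N$ to $W$.

Fix integers $k\ge1$ and $C_0\ge2$, and let $N\ge W$. Let $S$ be a symmetric $N\times N$ matrix with
\begin{equation}\label{S}
\sum_yS_{xy}=1,\qquad \frac{\mathbf 1_{0<|x-y|\le W}}{C_0W}\le S_{xy}\le\frac{C_0}{W}\,\mathbf 1_{|x-y|\le C_0W}.
\end{equation}
Let $H$ be real symmetric, with independent entries $H_{xy}$, $x\le y$, such that
\begin{equation}\label{H}
\bE H_{xy}=0,\qquad \bE|H_{xy}|^{4k}\le C_0W^{-2k},\qquad \bE|H_{xy}|^2=S_{xy}\ \text{ for }x\ne y.
\end{equation}
No regularity, translation invariance or positive definiteness of $S$ is assumed. Moments of order $4k$ of the off-diagonal entries already appear in the definition of $F_{2k}$. For $E\in(-2,2)$ put $\rho=\sqrt{4-E^2}/2\pi$ and
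\[
\bar F_{2k}(\xi)=\exp\Big\{-\frac{E}{2\rho}\sum_l\xi_l\Big\}\,
\frac{F_{2k}(E+\xi_1/N\rho,\dots,E+\xi_{2k}/N\rho)}{F_{2k}(E,\dots,E)}.
\]

Two objects enter the answer. The first is a \emph{resistance coordinate}. This is any solution $r\in\mathbb R^N$ of
\begin{equation}\label{r}
(1-S)r=\iota^+-\iota^-,
\end{equation}
where $\iota^-$ and $\iota^+$ are probability vectors with entries at most $C_0/W$, supported on the first and on the last $C_0W$ sites respectively. Thus $r$ is the voltage of a unit current through the network with conductances $S_{xy}$.

The second is a Grassmannian. Consider the space of quaternion Hermitian matrices
\[
\cV=\{X\in\mathbb C^{4k\times4k}:\ X^*=X,\ (\mathsf JX)^t=-\mathsf JX\},\qquad
\mathsf J=\begin{pmatrix}0&I_{2k}\\-I_{2k}&0\end{pmatrix},
\]
with the inner product $\langle X,X'\rangle=\tr XX'$, where $\tr=\frac12\Tr$. The unitary symplectic group $G=Sp(2k)$ acts on $\cV$ by conjugation. Set
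\[
\cM=\{Q\in\cV:\ Q^2=1,\ \tr Q=0\}\cong Sp(2k)/(Sp(k)\times Sp(k)).
\]
Let $\mu$ be the invariant probability measure on $\cM$ and $\Delta\le0$ the Laplace--Beltrami operator of the induced metric. Let $Q(t)$, $t\in\mathbb R$, be the stationary diffusion with generator $\Delta/2$. Finally, put
\[
\nu(Q)=\tr\hat\xi Q,\qquad \hat\xi=\mathrm{diag}\{\xi_1,\dots,\xi_{2k},\xi_1,\dots,\xi_{2k}\}.
\]

\begin{theorem}\label{thm}
Let $E\in(-2,2)$ and let $\mathcal K\subset\mathbb C^{2k}$ be compact. There are $c,C>0$, depending only on $k,C_0,E,\mathcal K$, such that for all $N\ge W\ge C$, all matrices (\ref{S})--(\ref{H}) and all $\xi\in\mathcal K$,
\begin{equation}\label{main}
\Big|\bar F_{2k}(\xi)-\bE\exp\Big\{-\frac{i\pi}{N}\sum_{x=1}^N\nu\Big(Q\Big(\frac{r_x}{\pi^2\rho^2}\Big)\Big)\Big\}\Big|\le CW^{-c}.
\end{equation}
The same holds for complex Hermitian $H$ with $\bE H_{xy}^2=0$ for $x\neq y$. In that case $\cV$ is the space of Hermitian $2k\times2k$ matrices, $\tr=\Tr$, $G=U(2k)$ and $\hat\xi=\mathrm{diag}\{\xi_1,\dots,\xi_{2k}\}$.
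\end{theorem}

\begin{corollary}\label{cor}
Under the same assumptions:
\begin{enumerate}
\item[(i)] $\bar F_{2k}(\xi)=\int_\cM e^{-i\pi\nu}d\mu+O(N/W^2+W^{-c})$;
\item[(ii)] $\bar F_{2k}(\xi)=1+O(W^2/N+W^{-c})$;
\item[(iii)] if $r_x=x/D+O(1/W)$ for some $D>0$, then, with the inner product of $L_2(\cM,\mu)$,
\[
\bar F_{2k}(\xi)=\big(e^{\tau\Delta-i\pi\nu}1,1\big)+O(W^{-c}),\qquad \tau=\frac{N}{2\pi^2\rho^2D}.
\]
\end{enumerate}
\end{corollary}

GOE satisfies our assumptions with $W=N$, so the integral in (i) is the GOE limit of \cite{BH,BS}. Part (iii) covers the usual band with reflecting ends,
\[
S_{xy}=f(x-y)+f(x+y-1)+f(2N+1-x-y),\qquad f(x)=\mathbf 1_{|x|\le W}/(2W+1),
\]
for which $r_x=x/D$ with $D=W(W+1)/6$.

It also covers (\ref{block}) for every $0<\beta<1/2$. There $r=j/\beta W$ on the $j$th block, so $D=\beta W^2$. For $k=1$ the manifold $\cM$ is a four-dimensional sphere of radius $\sqrt2$. Hence $-\tau\Delta$ has the eigenvalues $C^*j(j+3)$ with $C^*=n/(\beta W(2\pi\rho)^2)$. Taking $\xi_{1,2}=\pm\xi/2$, we recover the three limits of \cite{S20}, with $W\ll n$ in place of $W\le n/\log^2n$. (In the 2020 preprint, $C^*$ is stated without $\beta$. The factor is present in its kernel $K_*$ but is omitted in the formula for the eigenvalues.)

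We do not optimize $c$, and we do not treat periodic boundary conditions or profiles of unbounded range.

The Grassmann representation is standard, and it was combined with cumulants in \cite{S11}. The plan of reducing a transfer operator to a heat operator on the saddle manifold comes from \cite{FM,SS17,S19,S20}. To carry it out in the present generality, we split $S$ into local pieces and use Gaussian estimates which do not depend on the dimension. The transfer operators vary along the chain, so a renewal expansion replaces their spectral analysis.

\subsection{Notation}
The constants $c,C$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $k,C_0,E,\mathcal K$. We always take $W$ large. The matrix $H$ is real until Appendix B.
\begin{itemize}
\item $E=2\cos\alpha$ with $0<\alpha<\pi$, and $a=\sin\alpha=\pi\rho$.
\item From now on the pairings $\langle\cdot,\cdot\rangle$ and $(\cdot,\cdot)$ are complex bilinear. On $\cV_{\mathbb C}=\cV+i\cV$ we use the norm $|Z|^2=\tr ZZ^*$.
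\item $\cM_p=\{Q\in\cV:Q^2=1,\ \tr Q=2p\}$ for $|p|\le k$. Thus $\cM_0=\cM$ and $\dim\cM_p=4(k^2-p^2)$. The distance from $X\in\cV$ to $\bigcup_pa\cM_p$ is $\varrho(X)$.
\item Given $Q\in\cM_p$, we put $\sm=E/2-iaQ$, which is unitary. We use the coordinates
\begin{equation}\label{coord}
X=aQ+Y/\sqrt W,\qquad Y=s+b,\qquad sQ=-Qs,\quad bQ=Qb.
\end{equation}
Here $s$ is tangent and $b$ is normal to $\cM_p$.
\item $\|\cdot\|_{\mathsf p}$ is the $L_{\mathsf p}$ norm with respect to the standard Gaussian variables $\eta$, and $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm.
\end{itemize}

\section{Integral representation}

Cut $\{1,\dots,N\}$ into consecutive intervals $I_1,\dots,I_n$, called \emph{cells}, with $C_0W\le|I_j|<2C_0W$. If $N<C_0W$, take one cell. Put $I_j=\emptyset$ for other $j$. For an interval $I$ with $W\le|I|\le CW$ and a real vector $f$,
\begin{equation}\label{Poin}
\sum_{x,y\in I}S_{xy}(f_x-f_y)^2\ge c\min_t\sum_{x\in I}(f_x-t)^2,\qquad
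\sum_{x,y\in I}S_{xy}(f_x+f_y)^2\ge c\sum_{x\in I}f_x^2.
\end{equation}
For $|I|=W$ this follows from (\ref{S}) by comparison with the complete graph. In general, cover $I$ by a bounded number of such intervals, with consecutive ones overlapping by at least a half.

For $0\le j\le n$ let $S^{(j)}$ be the restriction of $S$ to $I_j\cup I_{j+1}$ with the two diagonal blocks halved. Then $S=\sum_jS^{(j)}$. Let $d^{(j)}_x\in[c,1]$ be the row sums of $S^{(j)}$, let $\hat d_j=\mathrm{diag}\,d^{(j)}$, and let $w_j=\sum_xd_x^{(j)}\asymp W$. Note that $\sum_jd^{(j)}_x=1$. Define
\[
T_j=\hat d_j^{-1/2}\big(S^{(j)}-w_j^{-1}d^{(j)}(d^{(j)})^t\big)\hat d_j^{-1/2}.
\]
Then $T_j\sqrt{d^{(j)}}=0$. By (\ref{Poin}) and (\ref{S}),
\begin{equation}\label{T}
\|T_j\|\le1-c,\quad |(T_j)_{xy}|\le\frac CW,\quad\|T_j\|_{HS}\le C,\quad |T_j|_{xx}\le(T_j^2)_{xx}^{1/2}\le\frac C{\sqrt W}.
\end{equation}

Take independent centered Gaussian vectors $X_j\in\cV$ with covariance $w_j^{-1}$ and $\eta_j\in\cV^{I_j\cup I_{j+1}}$ with covariance $1$. Using the complex symmetric square root given by the spectral theorem, put
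\[
\zeta^{(j)}=\hat d_j^{1/2}T_j^{1/2}\eta_j,\qquad Z_x=\sum_j\big(d^{(j)}_xX_j+\zeta^{(j)}_x\big)\in\cV_{\mathbb C}.
\]
Then $\sum_x\zeta_x^{(j)}=0$, and the bilinear covariance of $Z$ is $S\otimes1$.

Attach to each site a column $\theta_x=(\bar\psi_{x1},\dots,\bar\psi_{x,2k},\psi_{x1},\dots,\psi_{x,2k})^t$ of Grassmann variables. Set $\Theta_x=-\theta_x\theta_x^t\mathsf J$ and
\begin{gather*}
\chi_{xy}=\frac{\theta_x^t\mathsf J\theta_y}{1+\delta_{xy}},\qquad
V_{xy}=\log\bE e^{H_{xy}\chi_{xy}}-\frac{1+\delta_{xy}}2S_{xy}\chi_{xy}^2,\qquad V_j=\sum_{x\in I_j,\,y\ge x}V_{xy}.
\end{gather*}
Since $\chi_{xy}^{4k+1}=0$, only $4k$ moments are used. The element $V_j$ involves only the sites of $I_j\cup I_{j+1}$. For $Z\in\cV_{\mathbb C}$ define a functional on the algebra of one site by
\[
\ell_Z(f)=e^{ka^2-iE\,\tr Z/2}\int f\,e^{-\langle E/2+iZ,\Theta_x\rangle}d\theta_x.
\]

\begin{proposition}\label{p:rep}
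With a constant $C_N\neq0$ independent of $\xi$, the function $F_{2k}$ at the points $\lambda_l=E+\xi_l/N\rho$ equals
\[
C_N\exp\Big\{\sum_l\Big(\frac{E\xi_l}{2\rho}+\frac{\xi_l^2}{2N\rho^2}\Big)\Big\}\,
\bE\Big\{e^{-\frac{i}{N\rho}\sum_jw_j\langle\hat\xi,X_j\rangle}\Big(\bigotimes_x\ell_{Z_x}\Big)\big(e^{V_1+\dots+V_n}\big)\Big\}.
\]
\end{proposition}
\textit{Proof.} The Berezin formula for the determinant gives
\[
\prod_l\det(\lambda_l-H)=\int\exp\Big\{-\sum_x\langle E+\hat\xi/N\rho,\Theta_x\rangle+\sum_{x\le y}H_{xy}\chi_{xy}\Big\}\prod_xd\theta_x.
\]
We have $\langle\Theta_x,\Theta_y\rangle=-\frac12(\theta_x^t\mathsf J\theta_y)^2$. Therefore
\[
\bE e^{\sum H_{xy}\chi_{xy}}=e^{\sum V_j}e^{-\frac12\sum_{x,y}S_{xy}\langle\Theta_x,\Theta_y\rangle}=e^{\sum V_j}\,\bE e^{-i\sum_x\langle Z_x,\Theta_x\rangle}.
\]
The integrand is now a polynomial in the $X_j$. Shift every $X_j$, and hence every $Z_x$, by $iA$, where $A=E/2+\hat\xi/N\rho$. The Gaussian density acquires the factor $\exp\{\frac N2\langle A,A\rangle-i\sum_jw_j\langle A,X_j\rangle\}$. It remains to use $\sum_jw_jX_j=\sum_xZ_x$. $\Box$

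\section{Representation in the operator form}

The weight of one site is
\[
\cF(Z):=\ell_Z(1)=e^{ka^2-iE\,\tr Z/2}\,\mathrm{Pf}\big(\mathsf J(E/2+iZ)\big)/\mathrm{Pf}\,\mathsf J.
\]
Let $\varrho_0(Z)$ be the distance, in the norm $|\cdot|$, from $E/2+iZ$ to the unitary group. It is $1$-Lipschitz, and $\varrho_0\ge c\varrho$ on $\cV$. Apply $\log t\le\frac12(t^2-1)-\frac12(t-1)^2$ to the singular values of $E/2+iZ$. This gives $|\cF(Z)|\le\exp\{\frac12|Z|^2-\frac12\varrho_0(Z)^2\}$, with equality on $\bigcup_pa\cM_p$.

A \emph{monomial} is a product of factors $u^t\theta_x$ with unit vectors $u\in\mathbb C^{4k}$. Put
\[
\cF^*(Z)=\max\Big\{|\cF(Z)|,\ B^{-1}\sup_{\mathfrak f}|\ell_Z(\mathfrak f)|\Big\},
\]
where $\mathfrak f$ runs over the monomials of one site. The supremum is at most $Ce^{C|Z|}$, and $\varrho_0(Z)\le|Z|+C$. So we can fix $B\ge1$ so large that $\cF^*=|\cF|$ near $\bigcup_pa\cM_p$ and, for all $Z$,
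\begin{equation}\label{F*}
\cF^*(Z)\le\exp\{|Z|^2/2-\varrho_0(Z)^2/4\}.
\end{equation}

Let $\mathfrak A_j$ be the Grassmann algebra of the cell $I_j$, with $\mathfrak A_{n+1}=\mathbb C$. If a monomial involves $\mathsf s$ sites, $\mathsf o$ of them an odd number of times, give it the weight $(2B)^{\mathsf s}W^{-\mathsf o/8}$. The norm of $f\in\mathfrak A_j$ is the infimum of $\sum|c_i|\,\mathrm{weight}(\mathfrak f_i)$ over the expansions $f=\sum c_i\mathfrak f_i$ into monomials. Define
\[
\mathcal R_j:\mathfrak A_j\to\mathfrak A_{j+1},\qquad \mathcal R_jf=\Big(\bigotimes_{x\in I_j}\ell_{Z_x}\Big)(fe^{V_j}).
\]
For $Q\in\cM_p$ let $\ell^Q$ be the product over sites of the functionals $\ell_{aQ}/\cF(aQ)$. The next lemma is proved in Appendix A.

\begin{lemma}\label{l:R}
(i) $\|\mathcal R_j\|\le C\prod_{x\in I_j}\cF^*(Z_x)$.

(ii) The functional $\ell^Q$ on $\mathfrak A_j$ is bounded and Lipschitz in $Q$, uniformly in $W$. There are elements $\mathfrak b^Q_j\in\mathfrak A_{j+1}$, equivariant in $Q$, with $\|\mathfrak b_j^Q\|\le C$ and $\ell^Q(\mathfrak b_j^Q)=1$, such that for $\max_{x\in I_j}|Z_x-aQ|\le W^{-1/5}$
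\[
\mathcal R_j=\prod_{x\in I_j}\cF(Z_x)\,\big(e^{\gamma_j}\,\mathfrak b_j^Q\otimes\ell^Q+O(W^{-1/5})\big).
\]
Here, with $\kappa_{xx}=\bE H_{xx}^2-2S_{xx}$ and $\kappa_{xy}=\bE H_{xy}^4-3S_{xy}^2$ for $x<y$,
\begin{equation}\label{gamma}
\gamma_j=\frac{(\tr\sm)^2-\tr\sm^2}2\sum_{x\in I_j}\kappa_{xx}+\frac{(\tr\sm^2)^2-\tr\sm^4}2\sum_{x\in I_j,\,y>x}\kappa_{xy}=O(1).
\end{equation}
\end{lemma}

To make the transfer operators bounded we insert telescoping factors. Put
\[
\Omega_j=\omega_j+\frac14\sum_{x\in I_{j+1}}\frac{|\zeta_x^{(j)}|^2}{d_x^{(j)}}-\frac14\sum_{x\in I_j}\frac{|\zeta_x^{(j)}|^2}{d_x^{(j)}}+(\delta_{jn}-\delta_{j0})\,c_1W\varrho(X_j)^2.
\]
The constant $\omega_j=O(\sqrt W)$ makes the mean of the first three terms zero. The small constant $c_1>0$ is chosen in Section 5.

When we work in the cell $I_j$, the letters $X,\eta,\zeta,d$ refer to the index $j-1$, and the primed letters refer to the index $j$. Set
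\begin{align*}
\Phi_j&=\sum_{x\in I_j}\Big(\frac{d_x|X|^2+d'_x|X'|^2}2+\langle X,\zeta_x\rangle+\langle X',\zeta'_x\rangle\Big)+\Omega_{j-1}-\Omega_j,\\
K_j&=e^{-\Phi_j}\mathcal R_j,\qquad
K_{j,\xi}=K_j\exp\Big\{-\frac i{N\rho}\sum_{x\in I_j}\langle\hat\xi,d_xX+d_x'X'\rangle\Big\}.
\end{align*}
Let $\mathcal H_j$ be the $L_2$ space of $\mathfrak A_{j+1}$-valued functions of $(X_j,\eta_j)$, for the product of $d_jX=(w_j/2\pi)^{\dim\cV/2}dX$ and the law of $\eta_j$. We regard $K_j$ and $K_{j,\xi}$ as kernels of operators $\mathcal H_{j-1}\to\mathcal H_j$. The group $G$ acts isometrically on these spaces, by conjugation of $X,\eta$ and linearly on $\theta$, and $K_j$ commutes with this action.

Write $K_{ij}=K_j\cdots K_{i+1}$, and similarly for the other kernels. Put $e_0=e^{\Omega_0}$ and $e_n=e^{-\Omega_n}$. The terms $\langle X,\zeta_x\rangle$ cancel in $\sum_j\Phi_j$, so Proposition \ref{p:rep} becomes
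\begin{equation}\label{ratio}
\bar F_{2k}(\xi)=\big(1+O(N^{-1})\big)\frac{(e_n,K_{0n,\xi}e_0)}{(e_n,K_{0n}e_0)}.
\end{equation}
Dividing both $K_j$ and $K_{j,\xi}$ by a constant does not change this ratio.

\section{Sketch of the proof of Theorem \ref{thm}}

The kernel $K_j$ is concentrated where $X$ and $X'$ are within $O(W^{-1/2})$ of each other and of one of the manifolds $a\cM_p$. There it is close to a complex Gaussian kernel. This is proved in Section 5. The main difficulty is that $\eta$ has dimension of order $W$.

In Section 6 we multiply the Gaussian kernels. The normal and the $\eta$ variables decouple exponentially fast along the chain. The tangent variable spreads with a variance equal to the resistance. The manifolds with $p\ne0$ lose a constant factor in each cell.

In Section 7 we group the cells into segments of length about $W^\delta$. The operator of a segment is a heat operator on $\cM$ plus a small $G$-invariant error. The number of segments is arbitrary, so these errors cannot just be added. On constant functions, however, an invariant error only changes the normalization, and on the other harmonics it is dominated by the damping of the heat operator. This gives a bound uniform in $N$, and an expansion in $\xi$ then yields (\ref{main}).

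\section{Saddle-point analysis}

\begin{definition}
Let $v=(b,\eta)$, where $b$ ranges over a Euclidean space of bounded dimension and $\eta$ is a standard Gaussian vector. A function
\[
q(v)=q(0)+|\eta|^2/4-(v,Mv)/2,
\]
with $M$ complex symmetric, is \emph{admissible} if
\[
\Re M\ge c,\qquad \|M-1/2\|_{HS}\le C,\qquad |\bE\, q(0,\eta)|\le C.
\]
\end{definition}
For admissible $q,q'$ and some $\mathsf p>2$ we have
\begin{equation}\label{adm}
\|e^{q(b,\cdot)}\|_{\mathsf p}\le Ce^{-c|b|^2},\qquad \Big|\int\bE\, e^{q+q'}db\Big|\asymp1.
\end{equation}
Indeed, if $A$ is symmetric with $\Re A\le1-c$ and $\|A\|_{HS}\le C$, then
\[
\big|\bE\, e^{(\eta,A\eta)/2-\Tr A/2}\big|=\prod_{\lambda\in\mathrm{spec}\,A}|(1-\lambda)e^\lambda|^{-1/2}\asymp1.
\]
For the first bound in (\ref{adm}), apply this to $\mathsf p\,\Re q$ after completing the square in $\eta$. For the second, treat $b$ as additional Gaussian coordinates.

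Fix $Q\in\cM_p$. Since $(E/2+iaQ)^{-1}=\sm$, for small $z$ we have
\begin{equation}\label{Taylor}
\cF(aQ+z)=\cF(aQ)\exp\{\langle aQ,z\rangle+\tfrac12\tr(\sm z)^2+\varphi(z)\},
\end{equation}
where $\varphi(z)=O(|z|^3)$ is holomorphic. Use the coordinates (\ref{coord}) for $X$ and $X'$, and put
\[
z_x=Z_x-aQ=(d_xY+d_x'Y')/\sqrt W+\zeta_x+\zeta_x'.
\]
Let $\Phi_j^Q$ be obtained from $\Phi_j$ as follows. In the sum over $x$ replace $X,X'$ by $Y/\sqrt W,Y'/\sqrt W$. In the boundary terms replace $W\varrho(X)^2=|b|^2+O(|Y|^3/\sqrt W)$ by $|b|^2$, and likewise for $X'$. The linear terms of (\ref{Taylor}) cancel against those of $\Phi_j$, so the quadratic approximation of $K_j$ is
\[
K_j^Q=\big(\cF(aQ)e^{-ka^2}\big)^{|I_j|}e^{\gamma_j+q_j}\,\mathfrak b_j^Q\otimes\ell^Q,\qquad
q_j=\frac12\sum_{x\in I_j}\tr(\sm z_x)^2-\Phi_j^Q.
\]
The first factor has modulus $1$. Since $\sm s\sm=s$ for tangent $s$, the function $q_j$ depends on $s,s'$ only through $s'-s$.

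Put $\sh^2=|X-X'|^2+\varrho(X)^2+\varrho(X')^2$. Below, $\|K_j(X',X)\|_{\mathsf p}$ is the $L_{\mathsf p}$ norm in $(\eta,\eta')$ of the operator norm $\mathfrak A_j\to\mathfrak A_{j+1}$.

\begin{lemma}\label{l:cell}
The function $q_j$ is admissible in the variables $((s'-s,b,b'),(\eta,\eta'))$. There are $\mathsf p>2$ and $c_2>0$ such that
\begin{align}
\|K_j(X',X)\|_{\mathsf p}&\le Ce^{-cW\sh^2}&&\text{for all }X,X',\label{K1}\\
\|K_j(X',X)-K_j^Q(X',X)\|_2&\le CW^{-c_2}&&\text{for }|Y|,|Y'|\le W^{1/20}.\label{K2}
\end{align}
\end{lemma}
\textit{Proof.} The exponent $\mathsf p>2$ may decrease from line to line.

\emph{Step 1: a rough bound and admissibility.} Put $U_x=X+\zeta_x/d_x$ and $U'_x=X'+\zeta'_x/d'_x$. Then $Z_x=d_xU_x+d_x'U_x'$ and $d_x+d_x'=1$. Let $\mathsf T=(\eta,|T_{j-1}|\eta)+(\eta',|T_j|\eta')$. Apart from the terms with $c_1$, we have the identity
\begin{equation}\label{id}
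\frac12\sum_{x\in I_j}|Z_x|^2-\Re\Phi_j=\omega_j-\omega_{j-1}+\frac{\mathsf T}4-\frac12\sum_{x\in I_j}d_xd_x'|U_x-U_x'|^2.
\end{equation}
Since $\sum_x(|\zeta_x|^2+|\zeta'_x|^2)\le\mathsf T$ and $\varrho_0$ is Lipschitz,
\begin{equation}\label{coer}
W\sh^2\le C\sum_{x\in I_j}\big(|U_x-U_x'|^2+\varrho_0(Z_x)^2\big)+C\mathsf T.
\end{equation}
Fix $\varepsilon_0>0$ with $(1+\varepsilon_0)\|T_j\|\le1-c$ for all $j$. Combine Lemma \ref{l:R}(i), (\ref{F*}), (\ref{id}) and a small multiple of (\ref{coer}). For small $c_1$ we get
\[
\|K_j\|\le\exp\{C\sqrt W+(1+\varepsilon_0)\mathsf T/4-cW\sh^2\}.
\]
As $\Tr|T_j|\le C\sqrt W$, it follows that
\begin{equation}\label{rough}
\|K_j(X',X)\|_{\mathsf p}\le\exp\{C\sqrt W-cW\sh^2\}.
\end{equation}

Next, $\frac12\Re\,\tr(\sm z)^2=\frac12|z|^2-|\Im(\sm z)|^2$, where $\Im A=(A-A^*)/2i$. For $Y\in\cV$ we have $|\Im(\sm Y)|=a|b|$. Thus (\ref{id}) and (\ref{coer}), with this seminorm in place of $\varrho_0$, give for small $c_1$
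\[
\Re(q_j-q_j(0))\le(1+\varepsilon_0)\mathsf T/4-c\big(|s'-s|^2+|b|^2+|b'|^2\big).
\]
This is the condition $\Re M\ge c$. The blocks of $M-1/2$ in the variables $\eta,\eta'$ are sums of bounded matrices multiplied on both sides by square roots of the $T$'s. Their Hilbert--Schmidt norms are bounded by (\ref{T}) and H\"older's inequality for Schatten norms. The other blocks have bounded rank and norm. Finally, $\bE q_j=O(1)$ at $Y=Y'=0$, because the bilinear covariances of $\zeta_x,\zeta_x'$ are $O(1/W)$. Hence $q_j$ is admissible.

\emph{Step 2: proof of (\ref{K1}).} By (\ref{rough}) we may assume $\sh\le W^{-1/5}$. Choose $Q$ with $|X'-aQ|=\varrho(X')$. Then $s'=0$ and $|Y|^2+|Y'|^2\asymp W\sh^2$. Let $\Psi$ be a smooth interpolation between $\Re\varphi$ near $0$ and $C|z|^2$ outside a small ball. For large $C$, (\ref{F*}) and (\ref{Taylor}) give
\[
\|K_j\|\le C|e^{q_j}|\exp\Big\{\sum_{x\in I_j}\Psi(z_x)+CW^{4/5}\sh^2\Big\}.
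\]
The fourth derivatives of $\Psi$ are bounded, and $|\nabla\Psi(z)|\le C\min\{|z|,|z|^2\}$. By (\ref{adm}) and H\"older's inequality, it remains to estimate the mean of $e^f$, where $f=\mathsf q\sum_x\Psi(z_x)$ and $\mathsf q$ is a fixed large number.

Let $\varepsilon$ be a small constant. Split $(\eta,\eta')=\eta^{>}+\eta^{<}$ according to the spectral subspaces $|T|>\varepsilon$ and $|T|\le\varepsilon$. Write accordingly $z_x=z_x^>+z_x^<$, with the terms in $Y,Y'$ included in $z_x^>$. The vector $\eta^>$ has dimension at most $C\varepsilon^{-2}$. Moreover $(|T|\mathbf 1_{|T|>\varepsilon})_{xx}\le C/\varepsilon W$, so
\[
|z_x^>|\le C_\varepsilon W^{-1/2}(|Y|+|Y'|+|\eta^>|),\qquad |\bE\,z_x^<\otimes z_x^<|\le C_\varepsilon/W,\qquad \bE|z_x^<|^4\le C/W.
\]
The event $|\eta^>|>W^{3/10}$ has probability at most $e^{-cW^{3/5}}$. Its contribution obeys (\ref{K1}) by (\ref{rough}) and H\"older's inequality.

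Off this event, $|z_x^>|\le C_\varepsilon W^{-1/5}$. Let $\bE^<$ be the mean over $\eta^<$, and expand $\Psi$ at $z_x^>$ to third order. The odd terms have mean zero. Near $z_x^>$ the function $\Psi$ is the real part of a holomorphic function, so the mean of the quadratic term involves only the bilinear covariance. Therefore
\[
\bE^<f\le C_\varepsilon+C\sum_x|z_x^>|^3.
\]
We now use the Maurey--Pisier inequality $\bE e^{f-\bE f}\le\bE e^{\pi^2|\nabla f|^2/8}$ for functions of a standard Gaussian vector \cite{Pi}. The gradient in $\eta^<$ satisfies
\[
|\nabla f|^2\le C\mathsf q^2\varepsilon\Big(\sum_x|z_x^>|^4+\Xi^2\Big),\qquad \Xi^2=\sum_x\min\{|z_x^<|^2,|z_x^<|^4\}.
\]
The function $\Xi$ is $C$-Lipschitz and $\bE\,\Xi^2\le C$, with $C$ independent of $\varepsilon$. By Gaussian concentration, $\bE\exp\{C\mathsf q^2\varepsilon\,\Xi^2\}\le C$ once $\varepsilon$ is small. With this $\varepsilon$ fixed,
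\[
\bE^<e^f\le C\exp\{CW^{-1/5}(W\sh^2+|\eta^>|^2)\}.
\]
Integration over $\eta^>$ proves (\ref{K1}).

\emph{Step 3: proof of (\ref{K2}).} Now $z_x$ has mean $O(W^{-9/20})$ and bilinear covariance $O(1/W)$. Let $P$ be the cubic or the quartic Taylor term of $\varphi$. Its derivatives satisfy $|\bE P^{(l)}(z_x)|\le CW^{-9(3-l)/20}$ for $0\le l\le3$. By (\ref{T}), the sesquilinear covariance $\Gamma$ of $z$ has $\|\Gamma\|_{HS}\le C$ and $|\Gamma_{xy}|\le CW^{-1/2}$. The Wiener chaos expansion gives
\[
\mathrm{Var}\sum_xP(z_x)\le C\sum_{l=1}^4\sum_{x,y}|\Gamma_{xy}|^l\,|\bE P^{(l)}(z_x)|\,|\bE P^{(l)}(z_y)|\le CW^{-1/2}.
\]
Also $\bE\sum_xP(z_x)=O(W^{-7/20})$. Hence, outside an event of probability $O(W^{-1/4})$,
\[
\max_x|z_x|\le W^{-1/4}\log W,\qquad \Big|\sum_x\varphi(z_x)\Big|\le CW^{-1/8}.
\]
In that case Lemma \ref{l:R}(ii) gives $\|K_j-K_j^Q\|\le CW^{-1/8}|e^{q_j}|$. On the exceptional event use H\"older's inequality with (\ref{K1}) and (\ref{adm}). $\Box$

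\section{Analysis of the Gaussian operators}

Fix $0\le i<j\le n$. On $I=I_{i+1}\cup\dots\cup I_j$ put
\[
S'=\sum_{i<l<j}S^{(l)},\qquad d^-=d^{(i)}\mathbf 1_{I_{i+1}},\qquad d^+=d^{(j)}\mathbf 1_{I_j}.
\]
Then $(1-S')\mathbf 1=d^-+d^+$. The matrix $S'$ is zero or irreducible, so $\|S'\|<1$. Thus $f=(1-S')^{-1}d^+$ and $1-f=(1-S')^{-1}d^-$ are nonnegative. Define the resistance $R_{ij}$ by
\[
R_{ij}^{-1}=(1-f,d^+)=(f,d^-).
\]
Let $x_j$ be the last site of $I_j$, and let $x_0=1$.

\begin{lemma}\label{l:res}
The oscillation of $r$ on any two adjacent cells is $O(1/W)$. Moreover,
\[
R_{ij}=r_{x_j}-r_{x_i}+O(1/W),\qquad R_{ij}\asymp(j-i)/W.
\]
\end{lemma}
\textit{Proof.} Let $o$ be the largest of these oscillations. Summing (\ref{r}) over $\{x:r_x>t\}$ gives $\sum_{r_x>t\ge r_y}S_{xy}(r_x-r_y)\le1$. Integrate in $t$ over the range of $r$ on $I'=I_{l-1}\cup\dots\cup I_{l+2}$. We get $\sum_{x,y\in I'}S_{xy}(r_x-r_y)^2\le Co$. By (\ref{Poin}), $\sum_{x\in I'}(r_x-\bar r)^2\le Co$ for some number $\bar r$. Since $r=Sr+O(1/W)$, the Schwarz inequality gives $|r_x-\bar r|\le C\sqrt{o/W}+C/W$ on $I_l\cup I_{l+1}$. Hence $o\le C/W$.

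On $I$ we have $(1-S')r=g^-+g^+$, where
\begin{align*}
g^-&=(S^{(i)}r-\iota^-)\mathbf 1_{I_{i+1}}=d^-\big(r_{x_i}+O(1/W)\big),\\
g^+&=(S^{(j)}r+\iota^+)\mathbf 1_{I_j}=d^+\big(r_{x_j}+O(1/W)\big).
\end{align*}
Summing (\ref{r}) over $x\le x_j$ gives $(\mathbf 1,g^+)-(d^+,r)=1$. Also $(d^+,r)=(f,g^-+g^+)$. Therefore
\[
1=(1-f,g^+)-(f,g^-)=R_{ij}^{-1}\big(r_{x_j}-r_{x_i}+O(1/W)\big).
\]
In particular $R_{ij}\le C(j-i)/W$. For the lower bound, insert a linear function into
\[
R_{ij}^{-1}=\min_g\Big\{\frac12\sum_{x,y}S'_{xy}(g_x-g_y)^2+(d^-,g^2)+(d^+,(1-g)^2)\Big\}.\qquad\Box
\]

For the product $K^Q_{ij}$, unprimed variables refer to the index $i$ and primed ones to $j$. Write $v=(b,\eta)$ and $v'=(b',\eta')$. Let $\mathcal N_\sigma$ be the Gaussian density with covariance $\sigma\cdot1$ on the tangent space at $Q$.

\begin{lemma}\label{l:Gauss}
For $Q\in\cM_p$ the kernel of $K_{ij}^Q$ is
\begin{equation}\label{KQ}
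\mathcal Z_{ij}^{(p)}\,\mathcal N_{WR_{ij}}\big(s'-s-\mathsf l(v',v)\big)\,e^{q^+_{ij}(v')+q^-_{ij}(v)+(v',Av)}\,\mathfrak b_j^Q\otimes\ell^Q.
\end{equation}
Here $\mathsf l$ is a linear map with complex coefficients, $\|\mathsf l\|\le C$, and $\|A\|_{HS}\le Ce^{-c(j-i)}$. The functions $q^\pm_{ij}$ and the whole exponent are admissible. The constants satisfy
\begin{equation}\label{Z}
|\mathcal Z^{(p)}_{j-1,j}|\asymp1,\qquad|\mathcal Z^{(p)}_{ij}|\asymp|\mathcal Z^{(p)}_{il}\mathcal Z^{(p)}_{lj}|,\qquad
|\mathcal Z^{(p)}_{ij}|\le Ce^{-cp^2(j-i)}|\mathcal Z^{(0)}_{ij}|.
\end{equation}
\end{lemma}
\textit{Proof.} Use the variables $v_l$ and the increments $s_l-s_{l-1}$. Up to a constant, the scalar part of the integrand, including the densities of the inner $\eta_l$, is
\[
\exp\{(|\eta|^2+|\eta'|^2)/4-(\mathbf v,\mathbf M\mathbf v)/2\},
\]
where $\mathbf v$ collects all these variables. By Lemma \ref{l:cell}, $\mathbf M$ is block tridiagonal, $\Re\mathbf M\ge c$ and $\|\mathbf M\|\le C$.

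Take the Fourier transform in $s'-s$. This amounts to integrating, with a linear source, over all the variables other than $v,v'$. Mark those variables by $\circ$ and $v,v'$ by $\partial$. We obtain (\ref{KQ}) with a covariance still to be identified. The matrix of the exponent is the Schur complement
\[
M=\mathbf M_{\partial\partial}-\mathbf M_{\partial\circ}\mathbf M_{\circ\circ}^{-1}\mathbf M_{\circ\partial},
\]
and $\mathsf l$ is the sum of the increment components of $-\mathbf M_{\circ\circ}^{-1}\mathbf M_{\circ\partial}$.

For a small constant $\varepsilon$, the series $\mathbf M_{\circ\circ}^{-1}=\varepsilon\sum_h(1-\varepsilon\mathbf M_{\circ\circ})^h$ converges geometrically. So the blocks of the inverse decay exponentially away from the diagonal. Since $\|\mathbf M_{\partial\circ}\|_{HS}\le C$, the bounds on $\mathsf l$ and $A$ follow. For the same reason the correction to $\mathbf M_{\partial\partial}$ has bounded trace norm, so it changes the means by $O(1)$. Further, $(\bar u,Mu)=(\bar{\mathbf u},\mathbf M\mathbf u)$ for $\mathbf u=(u,-\mathbf M_{\circ\circ}^{-1}\mathbf M_{\circ\partial}u)$, whence $\Re M\ge c$. This proves admissibility, with $q_{ij}^+(0)=\omega_j$ and $q_{ij}^-(0)=-\omega_i$.

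To find the covariance and the constant, set $v=v'=0$ and $s=0$. The inner variables then have their original Gaussian weights, and $z-d^+s'/\sqrt W$ is centered with bilinear covariance $S'$. The scalar integral equals $e^{\omega_j-\omega_i}$ times
\[
e^{-(\mathbf 1,d^+)|s'|^2/2W}\,\bE\, e^{\frac12\sum_x\tr(\sm z_x)^2}=e^{-|s'|^2/2WR_{ij}}\prod_\lambda\det(1-\lambda S')^{-1/2},
\]
where $\lambda$ runs over the eigenvalues of $z\mapsto\sm z\sm$ on $\cV_{\mathbb C}$. So the covariance is $WR_{ij}$, and
\begin{equation}\label{Zf}
|\mathcal Z_{ij}^{(p)}|=(2\pi WR_{ij})^{\dim\cM_p/2}\exp\Re\Big\{\sum_{l=i+1}^j\gamma_l+\sum_{h\ge1}\frac{\Tr S'^h}{2h}\sum_\lambda\lambda^h\Big\}.
\end{equation}
This gives the first relation in (\ref{Z}). For the second, integrate $K^Q_{ij}=K^Q_{lj}K^Q_{il}$ over $s'-s$ at $v=v'=0$, and apply (\ref{adm}) to $q^+_{il}$ and $q^-_{lj}$.

For the third, diagonalize $Q$. A diagonal entry of a quaternion Hermitian matrix has one real component and an off-diagonal entry has four. Hence
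\[
\sum_\lambda\lambda^h=2(\tr\sm^h)^2-\tr\sm^{2h},\qquad \tr\sm^h=2k\cos h\alpha-2ip\sin h\alpha.
\]
By (\ref{gamma}), the part of the exponent in (\ref{Zf}) which depends on $p$ is $-4p^2\sum_hA_h\sin^2h\alpha$, where $A_h=\Tr S'^h/h\ge0$ for $h\ge3$ and
\begin{equation}\label{A}
A_1=\Tr S'+\frac12\sum_{x\in I}\kappa_{xx},\qquad A_2=\frac12\Tr S'^2+\frac12\sum_{x\in I,\,y>x}\kappa_{xy}.
\end{equation}
We have $\kappa_{xx}\ge-2S_{xx}$ and $\kappa_{xy}\ge-2S_{xy}^2$, and $S'=S$ away from the two end cells. So $A_1,A_2\ge-C$. The lower bound in (\ref{S}) gives $A_3,A_4\ge c(j-i)-C$. Finally, $\sin3\alpha$ and $\sin4\alpha$ do not vanish together, and $\dim\cM_p\le\dim\cM_0$. $\Box$

From now on we divide $K_j$, $K_{j,\xi}$ and $K_j^Q$ by $\mathcal Z^{(0)}_{0j}/\mathcal Z^{(0)}_{0,j-1}$, where $\mathcal Z_{00}^{(0)}=1$. This number has modulus of order one, so Lemma \ref{l:cell} remains true. By (\ref{Z}) we now have
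\begin{equation}\label{Zn}
|\mathcal Z_{ij}^{(0)}|\asymp1,\qquad|\mathcal Z_{ij}^{(p)}|\le Ce^{-cp^2(j-i)}.
\end{equation}

Put $u^+=e^{q^+_{ij}}\mathfrak b_j^Q$ and $u^-=e^{q^-_{ij}}\ell^Q$. With $l=j-i$, let
\[
\mathsf g_l=l^{-\dim\cM_p/2}\exp\{-c(p^2l+|b|^2+|b'|^2+|s'-s|^2/l)\}.
\]
Then
\begin{equation}\label{env}
\|K_{ij}^Q\|_2\le C\mathsf g_l,\qquad
\big\|K_{ij}^Q-\mathcal Z_{ij}^{(p)}\mathcal N_{WR_{ij}}(s'-s)\,u^+\otimes u^-\big\|_2\le Cl^{-1/2}\mathsf g_l.
\end{equation}
For bounded $l$ this follows by composing the bounds (\ref{adm}) for single cells. For large $l$, the two kernels differ by a factor $e^\epsilon$ with
\[
|\epsilon|\le Cl^{-1/2}\big(|s'-s|^2/l+|\mathsf l(v',v)|^2\big)+|(v',Av)|.
\]
The map $\mathsf l$ has bounded rank. So (\ref{env}) follows from $|e^\epsilon-1|\le|\epsilon|e^{|\epsilon|}$, (\ref{adm}) and H\"older's inequality.

\section{Analysis of the full product}

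Let $L=\lfloor W^\delta\rfloor$ and $\varepsilon=L^{-1/2}$, where $\delta>0$ is small in terms of $c_2$ and $k$. The \emph{row norm} of a kernel $K$ is
\[
\sup_{X'}\int\|K(X',X)\|_2\,W^{\dim\cV/2}dX,
\]
and the \emph{column norm} is defined symmetrically. Both are submultiplicative when the constant in each measure $d_jX$ is used, and together they bound the operator norm by the Schur test. The \emph{weighted} norms contain the additional factor $\varpi=1+W|X'-X|^2/L$.

\begin{lemma}\label{l:short}
Let $0<j-i\le2L$. Suppose that $X'=aQ+b'/\sqrt W$, where $Q\in\cM_p$, $b'$ is normal and $|b'|\le\log W$. Then
\[
\int\|K_{ij}(X',X)-K_{ij}^Q(X',X)\|_2\,\varpi\,d_iX\le W^{-c_2/2}.
\]
For all other $X'$ this holds with $0$ in place of $K^Q_{ij}$. The same statements hold with the roles of $X$ and $X'$ exchanged. In particular, $K_{ij}$ has bounded row and column norms.
\end{lemma}
\textit{Proof.} Let $\hat K_l$ be $K_l$ restricted to $\sqrt W\sh\le\log W$. A path which starts at $X'$ and contributes to $\hat K_{ij}$ stays in the ball $|Y|\le W^{2\delta}$. So we may replace the rows of each $\hat K_l$ outside this ball by those of $K_l^Q$. By Lemma \ref{l:cell}, the resulting kernel differs from $K^Q_l$ by $O(W^{-c_2}\log^CW)$ in the row norm.

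All products of consecutive $K_l^Q$ have bounded row norms, by (\ref{env}). Expanding around them, we find that the rows of $\hat K_{ij}$ and $K^Q_{ij}$ at $X'$ differ by $O(LW^{-c_2}\log^CW)$. The weight costs $O(W^{4\delta})$ in the ball. Outside the ball only a Gaussian tail of $K^Q_{ij}$ remains. For the other $X'$ the row of $\hat K_{ij}$ vanishes.

To remove the restriction, use the submultiplicative weight $(1+\sqrt W|X'-X|)^2\ge\varpi$. With this weight, products of at most $2L$ consecutive $\hat K_l$ have row norm at most $W$, by what we have just proved. By (\ref{K1}), $K_l-\hat K_l$ has row norm at most $e^{-c\log^2W}$. So $K_{ij}-\hat K_{ij}$ is smaller than any power of $W$. Columns are treated in the same way. $\Box$

Let us include $\xi$. Choose a bounded Lipschitz function $\mathsf f$ on $\cV$ which equals $-i\langle\hat\xi,X\rangle/\rho$ for $\varrho(X)\le1$. Put $\vartheta_{ij}=|I_{i+1}\cup\dots\cup I_j|/N$. For $i<l\le j$,
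\[
e^{-\vartheta_{il}\mathsf f(X')}K_{l,\xi}\,e^{\vartheta_{i,l-1}\mathsf f(X)}=K_l\,e^{O(\vartheta_{ij}\sh)}.
\]
By (\ref{K1}), this operator differs from $K_l$ by $O(\vartheta_{ij}W^{-1/2})$. Multiplying and using Lemma \ref{l:short}, we get
\begin{equation}\label{xi}
K_{ij,\xi}=e^{\vartheta_{ij}\mathsf f}K_{ij}+O(\vartheta_{ij}LW^{-1/2}),\qquad j-i\le2L.
\end{equation}

Let $\mathcal T$ be the tube of points $X=aQ+b/\sqrt W$ with $Q\in\cM$, $b$ normal and $|b|\le\log W$. Equip $\cM$ with the measure $dQ$ equal to $(a\sqrt W)^{\dim\cM}$ times the Riemannian volume. Let $|\cM|$ be its total mass. On $\mathcal T$,
\begin{equation}\label{tube}
W^{\dim\cV/2}dX=\big(1+O(|b|/\sqrt W)\big)dQ\,db,\qquad \mathsf f(X)=-i\pi\nu(Q)+O(|b|/\sqrt W).
\end{equation}
On each fiber of the tube, $\log e_0$ and $\log e_n$ are admissible by (\ref{T}). Hence $e_0$ and $e_n$ have norms $O(|\cM|^{1/2})$. Their parts outside $\mathcal T$ have norms $O(W^{-1/2}|\cM|^{1/2})$, because $\dim\cM_p\le\dim\cM-2$ for $p\neq0$.

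\subsection{Reduction to the heat operator}

Suppose that $n\ge L$. Choose $0=j_0<\dots<j_{n'}=n$ with $L\le j_h-j_{h-1}\le2L$. For $(i,j)=(j_{h-1},j_h)$ put
\[
\bK_h=K_{ij},\quad\bK_{h,\xi}=K_{ij,\xi},\quad\vartheta_h=\vartheta_{ij},\quad t_h=(r_{x_j}-r_{x_i})/a^2,\quad P_h=e^{t_h\Delta/2}.
\]
By Lemma \ref{l:res}, $t_h\asymp L/W$.

For $X=aQ+b/\sqrt W\in\mathcal T$, let $u^\pm(X)$ be the factors in (\ref{env}) for this segment, with base point $Q$, evaluated at $b$. Set $u^\pm=0$ outside $\mathcal T$. Define $\sU_h:L_2(\cM)\to\mathcal H_j$ and $\sV_{h-1}:\mathcal H_i\to L_2(\cM)$ by
\[
(\sU_hf)(X)=u^+(X)f(Q),\qquad(\sV_{h-1}F)(Q)=\int\bE\,u^-(X)F(X)\,db.
\]
Define $\sU_0$ and $\sV_{n'}$ in the same way from $e_0$ and $e_n$. All these operators are bounded and commute with $G$. By (\ref{adm}) and $\ell^Q(\mathfrak b^Q_j)=1$, the operator $\sV_h\sU_h$ is a constant with modulus of order one. We rescale $\sV_h$ so that $\sV_h\sU_h=1$.

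\begin{lemma}\label{l:seg}
After $\bK_h$ and $\bK_{h,\xi}$ are divided by a constant with modulus of order one,
\begin{align}
\bK_h&=\sU_hP_h\sV_{h-1}+\mathcal E_h,\label{seg}\\
\bK_{h,\xi}-\bK_h&=\sU_h(e^{-i\pi\vartheta_h\nu}-1)P_h\sV_{h-1}+O(\varepsilon\vartheta_h).\label{segxi}
\end{align}
Here $\mathcal E_h$ commutes with $G$, and its weighted row and column norms are $O(\varepsilon)$.
\end{lemma}
\textit{Proof.} We treat the rows; the columns are symmetric. If $X'\notin\mathcal T$, the row of $\bK_h$ is $O(\varepsilon)$ by Lemma \ref{l:short} and (\ref{env}). Let $X'\in\mathcal T$ have base point $Q'$. By the same results, we may replace the row by
\[
\mathcal Z^{(0)}_{ij}\mathcal N_{WR_{ij}}(s)\,u^+(X')\otimes u^-,
\]
where $s$, $b$ and $u^-$ refer to the base point $Q'$. By Lemma \ref{l:res}, replacing $WR_{ij}$ by $a^2Wt_h$ costs $O(1/L)$.

The heat kernel of a compact manifold of dimension $d$, with respect to the Riemannian volume, is
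\[
(2\pi t)^{-d/2}e^{-\dist^2/2t}\big(1+O(t+\dist^2)\big)+O(t^A)
\]
for $t\le1$ and every fixed $A$ \cite[Ch.~2]{BGV}. So in both kernels we may restrict to $|s|\le W^{2\delta}$ and $|b|\le\frac12\log W$. Such a point can be written as $X=g(aQ'+\tilde b/\sqrt W)g^{-1}$, with $\tilde b$ normal at $Q'$ and $g\in G$. For its base point $Q=gQ'g^{-1}$ we have
\[
\|g-1\|+|\tilde b-b|+\big|a\sqrt W\dist(Q,Q')-|s|\big|\le CW^{4\delta-1/2}.
\]
Rotation by $g$ changes $\ell^{Q'}$ by $O(\|g-1\|)$. It changes the matrix of $q_{ij}^-$ by $O(\|g-1\|)$ in the Hilbert--Schmidt norm, and it preserves the mean of $q^-_{ij}$ at $b=0$. By (\ref{adm}) and H\"older's inequality, the two versions of $u^-$ differ by $O(W^{-1/4})$ in $\|\cdot\|_2$. The same bound holds for the difference between $\mathcal N_{a^2Wt_h}(s)$ and the kernel of $P_h$ with respect to $dQ$, and for the error in the Jacobian (\ref{tube}).

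The weighted volume of the region is $O(W^{C\delta})$, so (\ref{seg}) follows. Now (\ref{segxi}) follows from (\ref{xi}) and (\ref{tube}). $\Box$

\begin{lemma}\label{l:prod}
There are numbers $\mathsf z_h$ with $\mathsf z_h/\mathsf z_{h-1}=1+O(\varepsilon)$ such that, in the operator norm and uniformly in $0\le i<j\le n'$,
\[
\frac{\mathsf z_i}{\mathsf z_j}\,\bK_j\cdots\bK_{i+1}=\sU_jP_j\cdots P_{i+1}\sV_i+O(\varepsilon).
\]
\end{lemma}
\textit{Proof.} Put $\Pi_h=1-\sU_h\sV_h$. Then $\Pi_h\bK_h=\Pi_h\mathcal E_h$ and $\bK_h\Pi_{h-1}=\mathcal E_h\Pi_{h-1}$. Define operators on $L_2(\cM)$ by $\mathcal A_{ii}=1$ and
\[
\mathcal A_{ij}=\sV_j\bK_j\cdots\bK_{i+1}\sU_i,\qquad
\Sigma_{lj}=\sV_j\mathcal E_j\Pi_{j-1}\mathcal E_{j-1}\cdots\Pi_{l+1}\mathcal E_{l+1}\sU_l.
\]
Insert $1=\sU_h\sV_h+\Pi_h$ between the factors and sort the terms by the last occurrence of $\sU_h\sV_h$. This gives the renewal equation
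\begin{equation}\label{ren}
\mathcal A_{ij}=P_j\mathcal A_{i,j-1}+\sum_{l=i}^{j-1}\Sigma_{lj}\mathcal A_{il}.
\end{equation}
The operator $\Pi_h$ is bounded in the supremum norm in $X$, and it moves $X$ by at most $2W^{-1/2}\log W$. So Lemma \ref{l:seg} gives, with $t=L/W$,
\begin{equation}\label{Sig}
\int|\Sigma_{lj}(Q',Q)|\big(1+\dist(Q',Q)^2/t\big)dQ\le(C\varepsilon)^{j-l}.
\end{equation}

Since $\cM$ is a compact symmetric space, $L_2(\cM)$ is a sum of pairwise inequivalent irreducible representations of $G$. On each of them an invariant kernel $\Sigma$ acts as the scalar $\int\Sigma(Q_0,Q)\phi(Q)dQ$, where $\phi$ is a zonal spherical function with pole $Q_0$ \cite[Ch.~IV--V]{He}. Fix such a component, and let $\lambda$ be the eigenvalue of $-\Delta/2$ on it. Then
\[
|\phi|\le1,\qquad|1-\phi(Q)|\le\lambda\,\dist(Q,Q_0)^2.
\]
Indeed, $\phi(gQ_0g^{-1})$ is the diagonal matrix element of a unitary representation at a unit vector $e$. Its gradient at $Q_0$ vanishes by the geodesic symmetry. Along a unit speed geodesic from $Q_0$ with generator $A$, its second derivative is bounded by $\|Ae\|^2$. The sum of these numbers over an orthonormal frame is $2\lambda$.

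Denote the scalars by the same letters as the operators, and mark their values on constant functions by the superscript $0$. Put $\varkappa=\min\{1,t\lambda\}$. By (\ref{Sig}),
\[
|\Sigma_{lj}|\le(C\varepsilon)^{j-l},\qquad|\Sigma_{lj}-\Sigma^0_{lj}|\le\varkappa(C\varepsilon)^{j-l},\qquad 1-P_j\asymp\varkappa.
\]
Let $\mathsf z_j=\mathcal A^0_{0j}$. Induction in (\ref{ren}) gives $\mathsf z_j/\mathsf z_{j-1}=1+O(\varepsilon)$.

Fix $i$. Put $\mathsf x_j=\mathcal A_{ij}\mathsf z_i/\mathsf z_j$ for $j\ge i$ and $\mathsf x_j=0$ for $j<i$. Equation (\ref{ren}) for $\mathcal A_{ij}$ and for $\mathcal A^0_{0j}$ yields, for $j>i$,
\[
\mathsf y_j:=\mathsf x_j-P_j\mathsf x_{j-1}=\sum_{l=0}^{j-1}\frac{\mathsf z_l}{\mathsf z_j}\big(\Sigma_{lj}\mathsf x_l-\Sigma_{lj}^0P_j\mathsf x_{j-1}\big).
\]
Assume that $|\mathsf x_h|\le2$ and $|\mathsf y_h|\le\varkappa+2^{i-h}$ for $i<h<j$. Then $|\mathsf x_l-\mathsf x_{j-1}|\le C(j-l)\varkappa+C2^{i-l}$ for all $l<j$. Hence
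\[
|\mathsf y_j|\le C\sum_{l<j}(C\varepsilon)^{j-l}\big((j-l)\varkappa+2^{i-l}\big)\le C\varepsilon(\varkappa+2^{i-j}).
\]
The same bound holds for the earlier indices, and so
\[
|\mathsf x_j-P_j\cdots P_{i+1}|\le\sum_{h=i+1}^j|\mathsf y_h|(1-c\varkappa)^{j-h}\le C\varepsilon.
\]
This closes the induction. The constant does not depend on the component. Therefore $\mathcal A_{ij}\mathsf z_i/\mathsf z_j=P_j\cdots P_{i+1}+O(\varepsilon)$ in the operator norm.

Finally, insert $1=\sU_h\sV_h+\Pi_h$ in $\bK_j\cdots\bK_{i+1}$ at all positions $i\le h\le j$. Collect the terms in which $\sU\sV$ occurs first at position $l$ and last at position $l'$. Their sum has norm at most $C(C\varepsilon)^{l-i+j-l'}\|\mathcal A_{ll'}\|$. For $(l,l')=(i,j)$ it equals $\sU_j\mathcal A_{ij}\sV_i$. The term without $\sU\sV$ has norm at most $(C\varepsilon)^{j-i}$. Summation over $l,l'$ proves the lemma. $\Box$

\subsection{Proof of Theorem \ref{thm} and Corollary \ref{cor}}

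\textbf{Long chains: $n\ge L$.} Divide $\bK_h$ and $\bK_{h,\xi}$ by $\mathsf z_h/\mathsf z_{h-1}$. Formula (\ref{segxi}) remains true. Expand $\prod_h\bK_{h,\xi}$ in the differences $\bK_{h,\xi}-\bK_h$. Apply (\ref{segxi}) to each difference and Lemma \ref{l:prod} to the products between them. Since $\sum_h\vartheta_h=1$, the total error in the terms with $l$ differences is at most $\varepsilon(2l+1)C^{l+1}/l!$. Thus
\[
\bK_{n',\xi}\cdots\bK_{1,\xi}=\sU_{n'}\,e^{-i\pi\vartheta_{n'}\nu}P_{n'}\cdots e^{-i\pi\vartheta_1\nu}P_1\,\sV_0+O(\varepsilon).
\]
By (\ref{tube}) and the remarks after it, $e_0=\sU_01+O(\varepsilon|\cM|^{1/2})$. With the same accuracy, the functional $(e_n,\cdot)$ equals $(1,\sV_{n'}\,\cdot)$ times a constant with modulus of order one. In particular, the denominator in (\ref{ratio}) has modulus of order $|\cM|$. The Markov property now gives
\[
\bar F_{2k}(\xi)=\bE\exp\Big\{-i\pi\sum_h\vartheta_h\,\nu\big(Q(r_{x_{j_h}}/a^2)\big)\Big\}+O(\varepsilon).
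\]
The oscillation of $r$ on a segment is $O(L/W)$. Replacing the sum by the one in (\ref{main}) therefore costs $O(\sqrt{L/W})$.

\medskip\noindent
\textbf{Short chains: $n<L$.} Put $\mathsf w(X')=\bE\,e_n(X')(K_{0n}e_0)(X')$. This function is $G$-invariant, and $|\mathsf w|\le Ce^{-c_1W\varrho^2}$ by Lemma \ref{l:short}. So (\ref{xi}) and (\ref{tube}) give
\[
(e_n,K_{0n,\xi}e_0)=(e_n,K_{0n}e_0)\int_\cM e^{-i\pi\nu}d\mu+O(LW^{-1/2}|\cM|).
\]
To bound the denominator from below, integrate $\mathsf w$ over a fiber of $\mathcal T$. Up to $O(W^{-c})$, we may replace $K_{0n}$ by (\ref{KQ}), and $W\varrho(X)^2$ in $e_0$ by $|b|^2$. The integration over $s$ removes $\mathcal N$. What remains is a constant of order one times $\mathcal Z_{0n}^{(0)}$ times an integral of the second type in (\ref{adm}). Hence $|(e_n,K_{0n}e_0)|\ge c|\cM|$ by (\ref{Zn}), and
\[
\bar F_{2k}(\xi)=\int_\cM e^{-i\pi\nu}d\mu+O(LW^{-1/2}).
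\]
The total oscillation of $r$ is $O(L/W)$, so (\ref{main}) follows. This proves Theorem \ref{thm} for real matrices. $\Box$

\medskip\noindent
\textit{Proof of Corollary \ref{cor}.} Put $\mathsf A=N^{-1}\sum_x\nu(Q(r_x/a^2))$. This is a bounded random variable.

(i) By Lemma \ref{l:res}, all the times $r_x/a^2$ lie in an interval $[t_0,t_0+CN/W^2]$. Given $Q(t_0)$, the mean and the mean square of $\mathsf A-\nu(Q(t_0))$ are $O(N/W^2)$. Now expand the exponential to second order.

(ii) The symmetry $Q\mapsto-Q$ gives $\bE\mathsf A=0$. By Lemma \ref{l:res}, $|r_x-r_y|\ge c|x-y|/W^2-C/W$. The spectral gap of $\Delta$ then gives
\[
\bE|\mathsf A|^2\le CN^{-2}\sum_{x,y}e^{-c|r_x-r_y|}\le CW^2/N.
\]

(iii) Up to $O(W^{-1/2})$ in the mean, $\mathsf A$ equals $\int_0^1\nu(Q(2\tau u))du$. The Feynman--Kac formula completes the proof. $\Box$

\section{Appendix A: Proof of Lemma \ref{l:R}}

Let $\ell_x=\ell_{Z_x}/\cF^*(Z_x)$ in part (i) and $\ell_x=\ell_{Z_x}/\cF(Z_x)$ in part (ii). In both cases $|\ell_x(1)|\le1$. Moreover, $\ell_x$ is bounded by $B$ on monomials and vanishes on those of odd degree. Write $\ell=\bigotimes_{x\in I_j}\ell_x$.

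By the definition of the norm, it is enough to test the operators on a monomial $\mathfrak f$. Let it involve $\mathsf s$ sites, and let $\mathcal O$ be the set of sites where its degree is odd. The value $\ell^Q(\mathfrak f)$ vanishes unless $\mathcal O=\emptyset$. It is bounded by $B^{\mathsf s}$ and has Lipschitz constant $C\mathsf sB^{\mathsf s}$ in $Q$. This proves the first claim of (ii).

For $x<y$ write $e^{V_{xy}}=e^{V^e_{xy}}(1+V^o_{xy})$, where $V^e_{xy}$ is even and $V_{xy}^o$ is odd in $\chi_{xy}$. Put $V^e_{xx}=V_{xx}$. By (\ref{H}), coefficientwise,
\[
V^o_{xy}=O(W^{-3/2}),\quad V^e_{xy}=\frac{\kappa_{xy}}{24}\chi_{xy}^4+O(W^{-3}),\quad V^e_{xx}=\frac{\kappa_{xx}}2\chi_{xx}^2+O(W^{-3/2}).
\]
Let $V^e$ be the sum of the $V^e_{xy}$ over $x\in I_j$, $y\ge x$. It is a combination of monomials which involve at most two sites and are even at each site. The sum of the moduli of their coefficients, which we call their mass, is $O(1)$. Those involving a given site have mass $O(1/W)$.

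Expand $\prod(1+V^o_{xy})$ as a sum over simple graphs. A graph contributes to $\ell(\mathfrak fe^{V_j})$ only if its set of vertices of odd degree in $I_j$ is $\mathcal O$. Its vertices of odd degree in $I_{j+1}$ are the odd sites of the resulting monomials. The graph is an edge-disjoint union of cycles and of paths which pair the vertices of odd degree.

Relative to the weight of $\mathfrak f$, the norm of its contribution is at most $C2^{-\mathsf s}$ times the following factors: $CW^{-3/2}$ for each edge, $W^{1/8}$ for each end of a path in $\mathcal O$, and $W^{-1/8}$ for each end in $I_{j+1}$. Sum these factors over single cycles and paths with $l$ edges:
\begin{itemize}
\item the cycles give $\sum_{l\ge3}C^lW^{-l/2}=O(W^{-3/2})$;
\item the paths from a given site of $\mathcal O$ give at most $W^{1/4}\sum_{l\ge1}C^lW^{-l/2}=O(W^{-1/4})$;
\item the paths with both ends in $I_{j+1}$ have $l\ge2$, because every edge meets $I_j$. They give $W^{-1/4}\sum_{l\ge2}C^lW^{1-l/2}=O(W^{-1/4})$.
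\end{itemize}
So all the nonempty graphs together contribute at most
\[
C2^{-\mathsf s}\big(e^{C(1+\mathsf s)W^{-1/4}}-1\big)=O(W^{-1/4}).
\]
The empty graph contributes $\ell(\mathfrak fe^{V^e})$. This vanishes unless $\mathcal O=\emptyset$, and its norm is at most $CB^{\mathsf s}$. Part (i) follows.

In part (ii) we have $\ell_x(1)=1$. So replacing $\ell$ by $\ell^Q$ in the last expression costs $O((1+\mathsf s)B^{\mathsf s}W^{-1/5})$. Expand $(V^e)^h$ into products of $h$ monomials. The products in which two factors share a site, or one factor shares a site with $\mathfrak f$, have mass at most $C^h(h^2+h\mathsf s)/W$. On all the other products $\ell^Q$ factorizes. Hence, with $\ell^Q$ acting on $I_j$ only,
\[
\ell^Q(\mathfrak fe^{V^e})=\ell^Q(\mathfrak f)\,\mathfrak b+O\big((1+\mathsf s)B^{\mathsf s}/W\big),\qquad\mathfrak b=\exp\ell^Q(V^e)\in\mathfrak A_{j+1},\quad\|\mathfrak b\|\le C.
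\]
Let $\sm_1,\dots,\sm_{2k}$ be the eigenvalues of $\sm$, each double eigenvalue being counted once. Then
\[
\ell^Q(e^{t\chi_{xx}})=\prod_l(1-t\sm_l),\qquad\ell^Q(e^{t\chi_{xy}})=\prod_l(1-t^2\sm_l^2).
\]
So the value of $\ell^Q$ on $V^e$, taken over both cells, is $\gamma_j+O(W^{-1/2})$. The same factorization argument on $I_{j+1}$ gives $\ell^Q(\mathfrak b)=e^{\gamma_j}+O(W^{-1/2})$. It remains to put $\mathfrak b_j^Q=\mathfrak b/\ell^Q(\mathfrak b)$. $\Box$

\section{Appendix B: The Hermitian case}

Take $\cV$, $\tr$ and $G$ as in the last part of Theorem \ref{thm}. Then $\cM_p$ is a complex Grassmannian of real dimension $2(k^2-p^2)$. It is again a compact symmetric space. The symmetry class was used in three computations.

First, put $\Theta_x=-\psi_x\psi_x^+$, where $\psi_x^+=(\bar\psi_{x1},\dots,\bar\psi_{x,2k})$. Then
\[
\langle X,\Theta_x\rangle=\psi_x^+X\psi_x,\qquad\langle\Theta_x,\Theta_y\rangle=-(\psi_x^+\psi_y)(\psi_y^+\psi_x).
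\]
For $x<y$ define
\begin{align*}
V_{xy}&=\log\bE e^{H_{xy}\psi_x^+\psi_y+\bar H_{xy}\psi_y^+\psi_x}+S_{xy}\langle\Theta_x,\Theta_y\rangle,\\
V_{xx}&=\log\bE e^{H_{xx}\psi_x^+\psi_x}+\tfrac12S_{xx}\langle\Theta_x,\Theta_x\rangle.
\end{align*}
Proposition \ref{p:rep} and (\ref{F*}) hold with the same proofs. In $\cF$, the ratio of Pfaffians becomes $\det(E/2+iZ)$.

Second, since $\bE H_{xy}^2=0$, the element $V_{xy}$ contains only cumulants of order at least three. So Appendix A applies, with parity referring to the total degree in $\psi_x^+\psi_y$ and $\psi_y^+\psi_x$. It gives (\ref{gamma}) with
\[
\kappa_{xx}=\bE H_{xx}^2-S_{xx}\ge-S_{xx},\qquad\kappa_{xy}=\bE|H_{xy}|^4-2S_{xy}^2\ge-S_{xy}^2.
\]

Third, in (\ref{Zf}) we now have $\sum_\lambda\lambda^h=(\tr\sm^h)^2$. The part of the exponent which depends on $p$ is $-2p^2\sum_hA_h\sin^2h\alpha$, where the $\kappa$'s in (\ref{A}) are doubled. Again $A_1,A_2\ge-C$, so (\ref{Z}) holds. The rest of the proof is unchanged. $\Box$

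\end{document}
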